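\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\sn}{\mathbb{S}^{n-1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kn}{\K^n}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fconvf}{{\mathrm{Conv}(\R^n;\R)}}
\newcommand{\fconvt}{{\mathrm{Conv}(\R^2;\R)}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\oz}{\operatorname{z}}
\newcommand{\om}{\operatorname{m}}
\newcommand{\os}{\operatorname{s}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Cof}{\operatorname{Cof}}
\newcommand{\diam}{\operatorname{diam}}
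\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\MA}{\mathrm{MA}}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}
\title{A McMullen Theorem for Valuations of Degree One\\ on Convex Bodies and Convex Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complete classification of continuous, translation invariant valuations of degree one on convex bodies is established: they are precisely the finite sums of integrals of continuous functions with respect to mixed area measures. No smoothness, simplicity, or rotation invariance is assumed. This determines all continuous, translation invariant valuations in three-dimensional space. The analogous result on convex functions involves mixed Monge--Amp\`ere measures. For functions of two variables, it removes the assumption of simplicity from the vector-valued Klain--Schneider theorem of Mouamine and Mussnig. The same method characterizes differences of convex functions and differences of support functions in every dimension, a problem that goes back to Alexandrov.
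\end{abstract}

{\small\tableofcontents}

\section{Introduction}
\paragraph{McMullen's Theorem}
We write $\Kn$ for the space of \textit{convex bodies}, the non-empty compact convex sets in $\Rn$, with the Hausdorff metric. A map $\oZ\colon\Kn\to\R$ is a \textit{valuation} if
\[
\oZ(K\cup L)+\oZ(K\cap L)=\oZ(K)+\oZ(L)
\]
whenever $K,L,K\cup L\in\Kn$, and it is \textit{homogeneous of degree $k$} if $\oZ(\lambda K)=\lambda^k\oZ(K)$ for $\lambda>0$. A basic problem of convex geometry is to find all valuations that are continuous and translation invariant. McMullen \cite{mcmullen77} proved that each of them is a sum of such valuations of degrees $0,\ldots,n$. Those of degree $0$ are constant, and those of degree $n$ are multiples of the volume $\vol_n$ by a theorem of Hadwiger \cite{hadwiger57}. Degree $n-1$ was settled by Hadwiger \cite{hadwiger51} in the plane and by McMullen \cite{mcmullen80} in general.

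\begin{theorem}[McMullen]
\label{thm:mcmullen}
A map $\oZ\colon\Kn\to\R$ is a continuous, translation invariant valuation that is homogeneous of degree $n-1$, if and only if there exists $f\in C(\sn)$ such that
\[
\oZ(K)=\int_{\sn} f(u)\d S_{n-1}(K,u)
\]
for every $K\in\Kn$.
\end{theorem}
\noindent
Here, $S_{n-1}(K,\cdot)$ is the surface area measure of $K$. These results solve the problem for $n=2$. They also account for all valuations that vanish on lower-dimensional bodies, by the Klain--Schneider theorem \cite{klain,schneider_simple}.

In the remaining degrees, the known descriptions either involve a limit or require more regularity. Goodey and Weil \cite{goodey_weil} associated a distribution on $\sn$ with each valuation of degree one and approximated the valuation by differences of mixed volumes. Alesker \cite{alesker01} proved McMullen's conjecture that mixed volumes span a dense subspace in every degree. Knoerr \cite{knoerr_finite} showed that smooth valuations are finite linear combinations of mixed volumes, and that continuous valuations in general are not. He also represented smooth measure-valued valuations on the sphere by mixed area measures with smooth densities \cite{knoerr_area}. To our knowledge, no counterpart of Theorem~\ref{thm:mcmullen} was available in any degree between $1$ and $n-2$, so that the problem remained open already in $\R^3$.

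\paragraph{Valuations of Degree One on Convex Bodies}
Let $S(K_1,\ldots,K_{n-1},\cdot)$ be the \textit{mixed area measure}, the polarization of $S_{n-1}$ with respect to Minkowski addition. We write $L[j]$ for an entry $L$ that is repeated $j$ times. Our main result is the following.

\begin{theorem}
\label{thm:bodies}
For $n\geq 3$ there is a number $N=N(n)$ with the following property. A map $\oZ\colon\Kn\to\R$ is a continuous, translation invariant valuation that is homogeneous of degree $1$, if and only if there exist $f_1,\ldots,f_N\in C(\sn)$ and $L_1,\ldots,L_N\in\Kn$ such that
\[
\oZ(K)=\sum_{i=1}^N\int_{\sn} f_i(u)\d S(K,L_i[n-2],u)
\]
for every $K\in\Kn$.
\end{theorem}
\noindent
These valuations are exactly the continuous, translation invariant, Minkowski additive functionals. The densities $f_i$ cannot be taken smooth in general, since $\oZ$ would then be a linear combination of mixed volumes. The representation is not unique, and we have not tried to minimize $N$. We make no claim about the degrees $2,\ldots,n-2$. For $n=3$ there are no such degrees, and we obtain a complete classification.

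\begin{corollary}
\label{cor:three}
A map $\oZ\colon\K^3\to\R$ is a continuous, translation invariant valuation, if and only if there exist $c_0,c_3\in\R$, $f_0,\ldots,f_N\in C(\mathbb S^2)$, and $L_1,\ldots,L_N\in\K^3$ such that
\[
\oZ(K)=c_0+\sum_{i=1}^N\int_{\mathbb S^2} f_i(u)\d S(K,L_i,u)+\int_{\mathbb S^2}f_0(u)\d S_2(K,u)+c_3\vol_3(K)
\]
for every $K\in\K^3$.
\end{corollary}

\paragraph{Valuations on Convex Functions}
Let $\fconvf$ be the space of convex functions $v\colon\Rn\to\R$ with the topology of pointwise convergence. Valuations on this space are defined as above, with pointwise maxima and minima in place of unions and intersections. A valuation is \textit{vertically translation invariant} if it is unchanged when a constant is added to $v$, and \textit{dually epi-translation invariant} if the same holds for all affine functions.

Colesanti, Ludwig, and Mussnig \cite{clm_hom} decomposed continuous, dually epi-translation invariant valuations into parts of degrees $0,\ldots,n$. They showed that the part of degree $0$ is constant, and that the part of degree $n$ is the integral of some $\zeta\in C_c(\Rn)$ with respect to the \textit{Monge--Amp\`ere measure} $\MA(v;\cdot)$. This gives a complete classification for $n=1$. In the other degrees, classifications are known under invariance or equivariance with respect to rotations \cite{clm_1,mm_hadwiger}. The next result needs no such assumption. It uses the \textit{mixed Monge--Amp\`ere measure} $\MA(v_1,\ldots,v_n;\cdot)$, the polarization of $\MA$.

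\begin{theorem}
\label{thm:functions}
Let $n\geq 2$ and $N=N(n+1)$. A map $\oZ\colon\fconvf\to\R$ is a continuous, dually epi-translation invariant valuation that is homogeneous of degree $1$, if and only if there exist $\zeta_1,\ldots,\zeta_N\in C_c(\Rn)$ and $w_1,\ldots,w_N\in\fconvf$ such that
\[
\oZ(v)=\sum_{i=1}^N\int_{\Rn}\zeta_i(x)\d\MA(v,w_i[n-1];x)
\]
for every $v\in\fconvf$.
\end{theorem}

\begin{corollary}
\label{cor:plane}
A map $\oZ\colon\fconvt\to\R$ is a continuous, dually epi-translation invariant valuation, if and only if there exist $c_0\in\R$, $\zeta_0,\ldots,\zeta_N\in C_c(\R^2)$, and $w_1,\ldots,w_N\in\fconvt$ such that
\[
\oZ(v)=c_0+\sum_{i=1}^N\int_{\R^2}\zeta_i(x)\d\MA(v,w_i;x)+\int_{\R^2}\zeta_0(x)\d\MA(v;x)
\]
for every $v\in\fconvt$.
\end{corollary}

A map $\oz\colon\fconvf\to\Rn$ is \textit{dually translation covariant} if $\oz(v+\langle y,\cdot\rangle)=\oz(v)+\oz^0(v)y$ for all $v$ and $y$, with some real-valued map $\oz^0$. Mouamine and Mussnig \cite{mm_klain} classified the continuous, dually translation covariant, vertically translation invariant valuations that are \textit{dually simple}, meaning that they vanish on functions which, up to a linear term, depend on fewer than $n$ variables. These valuations are the maps $v\mapsto\int\psi\d\MA(v;\cdot)+\om_\zeta(v)$ with $\psi\in C_c(\Rn;\Rn)$ and $\zeta\in C_c(\Rn)$. Here, $\om_\zeta$ is the continuous extension to $\fconvf$ of
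\[
\om_\zeta(v)=\int_{\Rn}\zeta(x)\nabla v(x)\det(\operatorname{D}^2v(x))\d x .
\]
In the plane we can drop simplicity altogether. Fix $\eta\in C_c^\infty(\R^2)$ with integral $1$ and set
\[
\os(v)=\int_{\R^2}\eta(x)\nabla v(x)\d x,\qquad \om_\zeta(v,w)=\frac12\,\frac{\mathrm d}{\mathrm dt}\Big|_{t=0^+}\om_\zeta(v+tw).
\]

\begin{corollary}
\label{cor:vector}
A map $\oz\colon\fconvt\to\R^2$ is a continuous, dually translation covariant, vertically translation invariant valuation, if and only if there exist $y_0\in\R^2$, $c_0\in\R$, and finitely many $\psi_i\in C_c(\R^2;\R^2)$, $\zeta_i\in C_c(\R^2)$, and $w_i\in\fconvt$ such that
\[
\oz(v)=y_0+c_0\os(v)+\sum_{i\geq1}\Big(\int_{\R^2}\psi_i\d\MA(v,w_i;\cdot)+\om_{\zeta_i}(v,w_i)\Big)+\int_{\R^2}\psi_0\d\MA(v;\cdot)+\om_{\zeta_0}(v)
\]
for every $v\in\fconvt$.
\end{corollary}

\paragraph{Differences of Convex Functions}
Valuations of degree one are linear functionals on differences of support functions or of convex functions, and our proofs also characterize these differences. A function on a bounded interval is a difference of Lipschitz convex functions exactly when its derivative has bounded variation. The search for a criterion in several variables goes back to Alexandrov \cite{alexandrov}. The property is local \cite{hartman}, but it cannot be tested along lines, nor along convex curves \cite{vesely_zajicek}. We show that it can be tested along the edges of convex polyhedral surfaces.

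Let $\Omega\subset\Rn$ be bounded, open, and convex, and let $f\in C(\Omega)$. A \textit{piecewise affine} convex function $w$, that is, a maximum of finitely many affine functions, divides $\Rn$ into relatively open polyhedral cells on which its subdifferential $\partial w$ is constant. For a one-dimensional cell $e$, let $\mu_e$ be the $(n-1)$-dimensional volume of $\partial w$ on $e$. In the plane, this is the length of the jump of $\nabla w$ across $e$. Let $\Var_e(f)\in[0,\infty]$ be the total variation of the distributional second derivative of $f|_{e\cap\Omega}$ with respect to arc length.

\begin{theorem}
\label{thm:dc}
For $n\geq2$ and $f\in C(\Omega)$, the following are equivalent.
\begin{enumerate}
\item[(i)] The function $f$ is a difference of two Lipschitz convex functions on $\Omega$.
\item[(ii)] For every $w\in\fconvf$, the distribution $g\mapsto\int_\Omega f\d\MA(g,w[n-1];\cdot)$ is a finite signed measure on $\Omega$.
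\item[(iii)] The sums $\sum_e\mu_e\Var_e(f)$ are bounded, as $w$ ranges over all piecewise affine convex functions with Lipschitz constant at most $1$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:ds}
For $n\geq3$, a function $f\in C(\sn)$ is a difference of two support functions, if and only if for every $L\in\Kn$ the distribution $g\mapsto\int_{\sn}f\d S(g,L[n-2],\cdot)$ is a signed measure.
\end{theorem}
\noindent
In both theorems, the mixed measures are extended linearly to smooth test functions $g$.

\paragraph{Plan of This Article}
Section~\ref{se:prelim} fixes notation and relates bodies to functions. Section~\ref{se:fields} contains three lemmas on which everything else rests. The first is a separation argument, modeled on a lemma of Lamari \cite{lamari}. It produces positive matrix fields, about which we only know an integral inequality. The second shows that each such field lies below the cofactor matrix of the radii of curvature of a single convex body of bounded size. Its proof adapts a technique of Chiose, Xiao, and Popovici \cite{chiose,xiao,popovici} from K\"ahler geometry, who combine Lamari's lemma with a suitably chosen Monge--Amp\`ere equation; see Lehmann and Xiao \cite{lehmann_xiao} for related inequalities between mixed volumes. The third lemma replaces matrix densities by scalar ones.

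We prove Theorems~\ref{thm:dc} and \ref{thm:ds} in Section~\ref{se:dc}, and Theorems~\ref{thm:bodies} and \ref{thm:functions} in Section~\ref{se:class}. The third lemma and the iteration in Section~\ref{se:class} follow the pattern of Nash's construction of $C^1$ isometric embeddings \cite{nash}. The corollaries are derived in Section~\ref{se:low}.

\section{Preliminaries}
\label{se:prelim}
Our reference for convex bodies is \cite{schneider_cb}. When we work on $\sn$, we assume $n\geq3$ and put
\[
r=n-2.
\]
Integrals without a specified measure are taken with respect to spherical Lebesgue measure, and $B^n$ is the unit ball. The letter $c$ stands for positive constants that depend only on $n$, unless we say otherwise. The integral $\int h_K$ of the support function is a multiple of the mean width of $K$. Hence $\diam K\leq c\int h_K$.

\paragraph{Fields on the Sphere}
A \textit{field} assigns to each $u\in\sn$ a symmetric endomorphism of $u^\perp$. We write $A:P=\operatorname{tr}(AP)$, and inequalities between fields are meant pointwise in the sense of quadratic forms. For a smooth function $g$, let
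\[
Qg=\nabla^2g+g\Id
\]
be the Hessian of the $1$-homogeneous extension of $g$, restricted to $u^\perp$. Then $g$ is a support function if and only if $Qg\geq0$, and $\int\operatorname{tr}Qg=(n-1)\int g$. For a smooth field $A$, define the function $Q^*A$ by $\int A:Qg=\int g\,Q^*A$ for all smooth $g$. If $f$ is merely continuous on an open set, then $Qf$ is the field-valued distribution $A\mapsto\int f\,Q^*A$. We put
\[
\oZ_A(K)=\int h_K\,Q^*A
\]
for $K\in\Kn$. This is a continuous, translation invariant valuation of degree one.

By \textit{averaging} we mean convolution with a smooth probability density on $\operatorname{SO}(n)$ that is supported near the identity. Averaging turns functions and field-valued measures into smooth objects, commutes with $Q$, and preserves semidefiniteness. It follows that a continuous function $f$ with $Qf\geq0$ on an open set has a locally convex homogeneous extension there. If the set is $\sn$, then $f$ is a support function.

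The cofactor matrix $\cof P$, which equals $\det(P)P^{-1}$ for invertible $P$, is a homogeneous polynomial of degree $r$ in the symmetric endomorphism $P$ of $u^\perp$. Let $\Cof(P_1,\ldots,P_r)$ be its polarization. Mixed area measures are weakly continuous in their entries. They extend multilinearly to differences of support functions, which include all smooth functions. For smooth $g_0,\ldots,g_r$,
\begin{equation}
\label{eq:density}
(n-1)\d S(g_0,g_1,\ldots,g_r,u)=Qg_0:\Cof(Qg_1,\ldots,Qg_r)\d u .
\end{equation}
By approximation, $S(g,L[r],\cdot)$ is supported in the support of $g$ for every smooth $g$ and $L\in\Kn$. The symmetry of mixed volumes gives
\begin{equation}
\label{eq:symm}
\int f\d S(g,g_1,\ldots,g_r,\cdot)=\int g\d S(f,g_1,\ldots,g_r,\cdot)
\end{equation}
for differences of support functions. Thus, if $A=g\Cof(Qg_1,\ldots,Qg_r)$ with smooth $g,g_1,\ldots,g_r$, then
\begin{equation}
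\label{eq:ZA}
Q^*A\d u=(n-1)\d S(g,g_1,\ldots,g_r,u),\qquad \oZ_A(K)=(n-1)\int g\d S(K,g_1,\ldots,g_r,\cdot).
\end{equation}
Finally, suppose that each of $g_1,\ldots,g_r$ is a difference of support functions of bodies in $\lambda B^n$. Multilinearity and the polarization formula give
\begin{equation}
\label{eq:polar}
S(g,g_1,\ldots,g_r,\cdot)=\sum_{l=1}^{4^r}b_l\,S(g,L_l[r],\cdot),
\end{equation}
where the bodies $L_l\subseteq B^n$ and the coefficients $|b_l|\leq c\lambda^r$ do not depend on $g$.

We also need the regularity theorem for the Minkowski problem \cite{cheng_yau,pogorelov}: if $\rho$ is a smooth, positive function on $\sn$ with $\int u\rho(u)\d u=0$, then there is $L\in\Kn$ with smooth support function such that $Qh_L>0$ and $\det Qh_L=\rho$.

\paragraph{From Bodies to Functions}
Functions on $\Rn$ correspond to bodies in $\R^{n+1}$; see \cite{knoerr_support,knoerr_ulivelli,hmu}. Let $u(x)=(x,-1)/\sqrt{1+|x|^2}$, which maps $\Rn$ onto the open lower hemisphere of $\mathbb S^n$. For a function $g$ on this hemisphere, put $\hat g(x)=\sqrt{1+|x|^2}\,g(u(x))$. In particular, $\hat h_K=h_K(\cdot,-1)$ is convex for $K\in\K^{n+1}$, and translating $K$ adds an affine function to it. The subdifferential of $\hat h_K$ at $x$ is the projection to $\Rn$ of the face of $K$ with normal $u(x)$. Therefore
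\begin{equation}
\label{eq:transfer}
\int_{\mathbb S^n}g\d S(K_1,\ldots,K_n,\cdot)=\int_{\Rn}\hat g\d\MA(\hat h_{K_1},\ldots,\hat h_{K_n};\cdot)
\end{equation}
for continuous $g$ with compact support in the open lower hemisphere, first for equal bodies and then by polarization. Mixed Monge--Amp\`ere measures are multilinear and weakly continuous \cite{clm_3}, and on an open set they depend only on the restrictions of their entries to that set.

\begin{lemma}
\label{le:extend}
Let $\Omega\subset\Rn$ be bounded, open, and convex.
\begin{enumerate}
\item[(a)] Every Lipschitz convex function on $\Omega$ is the restriction of $\hat h_K$ for some $K\in\K^{n+1}$.
\item[(b)] If $a,b$ are convex on $\Omega$ and $a+b=\hat h_M$ on $\Omega$, then $a=\hat h_K$ on $\Omega$ for some $K\in\K^{n+1}$ with $\diam K\leq c(\Omega)\diam M$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $K$ be the closed convex hull of all $(s,t)$ such that $\langle s,\cdot\rangle-t$ supports the function at a point of $\Omega$. This set is bounded in terms of $\Omega$ and of the supremum norm and Lipschitz constant of the function.

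For (b), let $\lambda=\diam M$ and $D=\diam\Omega$. Subtracting affine functions and translating $M$, we may assume that $a,b\geq0$ and that both vanish at some $x_0\in\Omega$. Then $0\in\partial\hat h_M(x_0)$, so $\hat h_M$ is $\lambda$-Lipschitz and $a,b\leq\lambda D$. Let $x\in\Omega$, $s\in\partial a(x)$, and $s'\in\partial b(x)$. We have $|s+s'|\leq\lambda$, and both $\langle s,y-x\rangle$ and $\langle s',y-x\rangle$ are at most $\lambda D$ for $y\in\Omega$. Hence $-2\lambda D\leq\langle s,y-x\rangle\leq\lambda D$ for all $y\in\Omega$. As $\Omega$ contains a ball, $|s|\leq c(\Omega)\lambda$, and the construction in (a) gives $K$.
\end{proof}

\section{Positive Fields and Cofactors}
\label{se:fields}
For an open set $U\subseteq\sn$, let $\cG(U)$ be the convex set of smooth fields $G\geq0$ with compact support in $U$ such that
\[
\oZ_G(K)\leq\int h_K
\]
for every $K\in\Kn$. Equivalently, $\int G:Qh\leq\int h$ for every smooth $h$ with $Qh\geq0$. Our first lemma says that these fields detect differences of support functions.

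\begin{lemma}
\label{le:control}
Let $f\in C(U)$ and $\gamma>0$. If $|\int f\,Q^*G|\leq\gamma$ for every $G\in\cG(U)$, then there exists $M\in\Kn$ with $\int h_M\leq2\gamma$ such that $Q(h_M+f)\geq0$ and $Q(h_M-f)\geq0$ on $U$.
\end{lemma}
\begin{proof}
Consider the field-valued distributions on $U$ with the weak* topology. The set of all $Qh_M$ with $\int h_M\leq\gamma$ is convex, and it is compact by translation invariance and Blaschke's selection theorem. The set of all $Qf+\Gamma$ with $\Gamma\geq0$ is closed and convex. Suppose that the two sets are disjoint. Then there is a smooth field $G$ with compact support in $U$ such that
\[
\beta:=\max\Big\{\oZ_G(M):\int h_M\leq\gamma\Big\}<\inf_{\Gamma\geq0}\Big(\int f\,Q^*G+\Gamma(G)\Big).
\]
The infimum is finite, so $G\geq0$ and the infimum equals $\int f\,Q^*G$. Since $G\neq0$, taking a ball for $M$ shows that $\beta>0$. Now $(\gamma/\beta)G$ belongs to $\cG(U)$ and violates the hypothesis.

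Thus $Qh_{M_+}\geq Qf$ on $U$ for some $M_+$ with $\int h_{M_+}\leq\gamma$. In the same way we find $M_-$ for $-f$, and we take $M=M_++M_-$.
\end{proof}

The next lemma is the heart of the argument. Note that the bound on $h$ does not depend on $G$.

\begin{lemma}
\label{le:dominate}
For every $G\in\cG(\sn)$ there exists $h\in C^\infty(\sn)$ such that
\[
0\leq h\leq c,\qquad Qh>0,\qquad \cof Qh\geq G .
\]
\end{lemma}
\begin{proof}
For a continuous field $H\geq0$, let $\cP(H)$ be the set of continuous fields $P>0$ with $\cof P>H$. If $\xi\in u^\perp$ is a unit vector, then $\langle(\cof P)\xi,\xi\rangle$ is the determinant of the quadratic form $P$ on the $r$-dimensional space $\{u,\xi\}^\perp$. The function $\det^{1/r}$ is concave and increasing on positive definite $r\times r$ matrices. Hence the non-empty open set $\cP(H)$ is closed under pointwise convex combinations and under the addition of positive semidefinite fields.

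Let $\gamma>0$ and suppose that there is no smooth $h$ with $Qh\in\cP(G)$ and $\int h\leq\gamma$. It suffices to prove that $\gamma\leq c$. Indeed, for larger $\gamma$ such an $h$ then exists, and after adding a linear function we have $0\leq h\leq c$.

\smallskip
\textit{Step 1: separation.} By the Hahn--Banach and Riesz theorems, there is a non-zero field-valued measure $\Gamma$ such that
\[
\int P:\mathrm d\Gamma\geq\sup\Big\{\int Qh:\mathrm d\Gamma\;\Big|\;h\text{ smooth},\ Qh\geq0,\ \int h\leq\gamma\Big\}
\]
for all $P\in\cP(G)$. As the left side is bounded below on $\cP(G)$, we have $\Gamma\geq0$. The supremum is therefore positive, and we scale $\Gamma$ so that it equals $\gamma$. Then $\int Qh:\mathrm d\Gamma\leq\int h$ for all smooth $h$ with $Qh\geq0$.

Put $G_1=G+\Id/(n-1)$, so that $\frac12G_1\in\cG(\sn)$. All rotations sufficiently close to the identity map $\cP(G_1)$ into $\cP(G)$. After averaging $\Gamma$, we therefore have a smooth field $\Gamma\in\cG(\sn)$ with
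\[
\sigma:=\inf\Big\{\int\Gamma:P\;\Big|\;P\in\cP(G_1)\text{ smooth}\Big\}\geq\gamma .
\]

\textit{Step 2: improving a competitor.} Let $P\in\cP(G_1)$ be smooth, $p=\Gamma:P$, and $\tau=\int p>0$. The function
\[
\rho(u)=1+\frac{p(u)+p(-u)}{\tau}
\]
is smooth, positive, and even. So there is a body $L$ containing the origin such that $W=Qh_L$ is smooth and positive definite with $\det W=\rho$. The surface area $\int\rho$ of $L$ depends only on $n$, and the isoperimetric inequality gives
\[
\int h_L\leq\int h_L\,\rho=n\vol_n(L)\leq c .
\]
Consequently,
\begin{equation}
\label{eq:two}
\int G_1:W\leq c\qquad\text{and}\qquad\int\Gamma:W\leq c .
\end{equation}
Define
\[
P'=\Big(\frac{2\,G_1:W}{\det W}\Big)^{1/r}W,\qquad p'=\Gamma:P' .
\]
A positive definite matrix is bounded by its trace times the identity. Applied to $W^{1/2}G_1W^{1/2}$, this gives $\cof P'=2(G_1:W)W^{-1}\geq2G_1$. Thus $P'$ is a smooth element of $\cP(G_1)$. Since $\det W\geq p/\tau$,
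\[
\min(p,p')^{r+1}\leq p\,(p')^r\leq2\tau\,(G_1:W)\,(\Gamma:W)^r .
\]
H\"older's inequality and \eqref{eq:two} now yield
\[
\int\min(p,p')\leq c\,\tau^{1/(r+1)} .
\]
For every smooth $\chi\colon\sn\to[0,1]$, the field $\chi P+(1-\chi)P'$ belongs to $\cP(G_1)$. Letting $\chi$ approach the indicator function of $\{p<p'\}$ in $L^1$, we obtain $\sigma\leq c\,\tau^{1/(r+1)}$. We can choose $P$ so that $\tau$ is arbitrarily close to $\sigma$. Hence $\sigma\leq c\,\sigma^{1/(r+1)}$, and since $r\geq1$, we conclude that $\gamma\leq\sigma\leq c$.
\end{proof}

The last lemma of this section writes fields that are dominated by a cofactor as combinations of mixed cofactors with bounded coefficients. For $d=(d_1,\ldots,d_m)$ and $I=(i_1,\ldots,i_r)\in\{1,\ldots,m\}^r$, we abbreviate
\[
d_I=(d_{i_1},\ldots,d_{i_r}),\qquad \Cof(Qd_I)=\Cof(Qd_{i_1},\ldots,Qd_{i_r}).
\]
It is essential that the constant below depends neither on $W$ nor on $d$.

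\begin{lemma}
\label{le:frame}
There is a number $m=m(n)$ with the following property. For every smooth field $W>0$, every $d\in C^\infty(\sn)^m$, and every $\delta>0$, there exists $e\in C^\infty(\sn)^m$ such that
\begin{enumerate}
\item[(a)] $|e_i|\leq\delta$ and $-W\leq Qe_i\leq W$ for $i=1,\ldots,m$,
\item[(b)] every smooth field $A$ with $-\cof W\leq A\leq\cof W$ can be written as
\[
A=\sum_Ig_I\Cof\big(Q(d+e)_I\big)
\]
with smooth functions $g_I$ that satisfy $|g_I|\leq c$ and vanish wherever $A$ does.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu=n(n-1)/2$. Fix unit vectors $a_1,\ldots,a_\nu\in\R^{n-1}$ such that the $a_s\otimes a_s$ form a basis of the symmetric matrices. Every positive definite matrix is a cofactor matrix, so the matrices $\Cof(a_{s_1}\otimes a_{s_1},\ldots,a_{s_r}\otimes a_{s_r})$ span the symmetric matrices as well.

For small $\varepsilon>0$, take a maximal $\varepsilon$-separated set $\{u_k\}$ in $\sn$. The \textit{small caps} of radius $\varepsilon$ around these points cover $\sn$. Each \textit{large cap} of radius $2\varepsilon$ meets fewer than $\kappa=\kappa(n)$ others. We can therefore color the indices $k$ with $\kappa$ colors so that large caps of equal color are disjoint. Choose smooth functions $0\leq\chi_k\leq1$ that equal $1$ on the small caps and are supported in the large ones. Put $m=3\nu\kappa$ and split $\R^m$ into $\kappa$ coordinate subspaces of dimension $3\nu$, one for each color.

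On the subspace that belongs to the color of $k$, the linear map $z\mapsto\sum_iz_iQd_i(u_k)$ has a kernel of dimension at least $2\nu$. Choose orthonormal vectors $y_{k,1},\ldots,y_{k,\nu},y'_{k,1},\ldots,y'_{k,\nu}$ in this kernel. Identify $u_k^\perp$ isometrically with $\R^{n-1}$, and let $\alpha_{k,s}=W(u_k)^{1/2}a_s\in u_k^\perp$. For $\lambda>0$, define the $\R^m$-valued functions
\[
z_{k,s}(u)=\cos(\lambda\langle\alpha_{k,s},u\rangle)\,y_{k,s}+\sin(\lambda\langle\alpha_{k,s},u\rangle)\,y'_{k,s},
\qquad e=-\frac1{4\nu\lambda^2}\sum_{k,s}\chi_k\,z_{k,s}.
\]
Let $R_{k,s}(u)$ be the tensor square of the projection of $\alpha_{k,s}$ to $u^\perp$. For fixed $\varepsilon$ and $\lambda\to\infty$ we have, uniformly on $\sn$,
\begin{equation}
\label{eq:Qe}
Qe_i=\frac1{4\nu}\sum_{k,s}\chi_k\,(z_{k,s})_i\,R_{k,s}+O(\lambda^{-1}).
\end{equation}
Since $R_{k,s}(u_k)\leq W(u_k)$, we have $R_{k,s}\leq2W$ on the $k$th large cap once $\varepsilon$ is small. For given $i$ and $u$, at most one $k$ contributes to \eqref{eq:Qe}. The main term thus lies between $-W/2$ and $W/2$, and (a) holds for large $\lambda$.

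To prove (b), let $u$ be a point of the $k$th small cap and put
\[
E_s=4\nu\sum_i(z_{k,s}(u))_i\,Q(d_i+e_i)(u).
\]
The vectors $z_{k',s'}(u)$ with $\chi_{k'}(u)\neq0$ are orthonormal. Hence \eqref{eq:Qe} gives
\[
E_s=R_{k,s}(u)+4\nu\sum_i(z_{k,s}(u))_i\,Qd_i(u)+O(\lambda^{-1}).
\]
The middle term would vanish if $Qd_i(u)$ were replaced by $Qd_i(u_k)$. It is therefore $O(\varepsilon)$, uniformly in $k$ and $\lambda$. Choosing first $\varepsilon$ small and then $\lambda$ large, we can make
\[
E_s'=W(u)^{-1/2}E_s\,W(u)^{-1/2}
\]
as close to $a_s\otimes a_s$ as we wish, uniformly in $u$, where $u^\perp$ is identified with $u_k^\perp$ by a small rotation. Then every $A'$ with $-\Id\leq A'\leq\Id$ is a linear combination of the $\Cof(E'_{s_1},\ldots,E'_{s_r})$ with coefficients bounded by $c$.

The map $A'\mapsto\det(W)\,W^{-1/2}A'W^{-1/2}$ sends $\Id$ to $\cof W$, and it sends $\Cof(E'_{s_1},\ldots,E'_{s_r})$ to $\Cof(E_{s_1},\ldots,E_{s_r})$. Expanding the $E_s$, we see that the linear map
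\[
T_u\colon(g_I)\mapsto\sum_Ig_I\Cof\big(Q(d+e)_I\big)(u)
\]
is onto, and that $A(u)$ has a preimage of norm at most $c$. The preimage of least norm, $T_u^*(T_uT_u^*)^{-1}A(u)$, depends smoothly on $u$ and vanishes where $A$ does.
\end{proof}

\section{Characterization of Differences of Convex Functions}
\label{se:dc}
Both theorems of this section follow from one local statement on the sphere.

\begin{proposition}
\label{prop:dc}
Let $U\subseteq\sn$ be open and $f\in C(U)$. Suppose that
\[
V(L)=\sup\Big\{\Big|\int_Uf\d S(g,L[r],\cdot)\Big|:g\in C_c^\infty(U),\ |g|\leq1\Big\}
\]
is finite for every $L\in\Kn$. Then there exists $M\in\Kn$ with $Q(h_M\pm f)\geq0$ on $U$.
\end{proposition}
\begin{proof}
The function $V$ is lower semicontinuous on the compact space of bodies in $B^n$. By Baire's theorem, it is bounded on a relative neighborhood of some $L_0$. There is $t_0>0$ such that this neighborhood contains $L_t=(1-t)L_0+tL$ for all $t\in[0,t_0]$ and all $L\subseteq B^n$. Since $\int f\d S(g,L_t[r],\cdot)$ is a polynomial of degree at most $r$ in $t$, Lagrange interpolation at $t=1$ shows that $V_0=\sup_{L\subseteq B^n}V(L)$ is finite.

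Let $G\in\cG(U)$ and choose $h$ by Lemma~\ref{le:dominate}. Lemma~\ref{le:frame} with $W=Qh$, $d=0$, and $\delta=1$ gives $G=\sum_Ig_I\Cof(Qe_I)$, where $g_I\in C_c^\infty(U)$ and $|g_I|\leq c$. Each $e_i=(h+e_i)-h$ is a difference of support functions of bodies in $cB^n$. By \eqref{eq:ZA} and \eqref{eq:polar},
\[
\Big|\int f\,Q^*G\Big|=(n-1)\Big|\sum_I\int f\d S(g_I,e_I,\cdot)\Big|\leq c\,V_0 .
\]
The claim follows from Lemma~\ref{le:control}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
The condition is necessary by \eqref{eq:symm}. If it holds, then Proposition~\ref{prop:dc} with $U=\sn$ gives $M$ such that $h_M+f$ is a support function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dc}]
We start with a formula. Let $w$ be piecewise affine and convex, let $v$ be smooth and strictly convex, and let $\sigma$ be a cell of $w$ of dimension $j$. On $\sigma$, the subdifferential of $w$ is a fixed polytope $F_\sigma$ orthogonal to $\sigma$, and $\partial(w+tv)(x)=F_\sigma+t\nabla v(x)$ for $t>0$. By Fubini's theorem, the restriction of $\MA(w+tv;\cdot)$ to $\sigma$ has density $t^j\vol_{n-j}(F_\sigma)\det\operatorname{D}^2(v|_\sigma)$ with respect to $j$-dimensional Hausdorff measure. Comparing the coefficients of $t$ gives
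\begin{equation}
\label{eq:edges}
n\int g\d\MA(v,w[n-1];\cdot)=\sum_e\mu_e\int_eg\,(v|_e)''\d s
\end{equation}
for $g\in C_c(\Rn)$, where $s$ is arc length. By linearity and locality, \eqref{eq:edges} holds for every $v$ that is smooth near the support of $g$. Below, $f_\varepsilon$ is a standard mollification of $f$.

\smallskip
(i)$\Rightarrow$(iii). We may assume that $f$ is convex and $\lambda$-Lipschitz, and by Lemma~\ref{le:extend} that it is defined on $\Rn$. If $w$ is $1$-Lipschitz, then \eqref{eq:edges} gives
\[
\sum_e\mu_e\int_e(f_\varepsilon|_e)''\d s=n\,\MA(f_\varepsilon,w[n-1];\Rn)\leq\MA(f_\varepsilon+w;\Rn)\leq(1+\lambda)^n\vol_n(B^n).
\]
Now let $\varepsilon\to0$ and use the lower semicontinuity of the total variation.

\smallskip
(iii)$\Rightarrow$(ii). Let $C$ be a bound for the sums in (iii), and let $\Omega_\varepsilon$ be the set of points at distance greater than $\varepsilon$ from the complement of $\Omega$. The class of functions $w$ in (iii) is invariant under translations of $\Rn$, so
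\[
\sum_e\mu_e\int_{e\cap\Omega_\varepsilon}|(f_\varepsilon|_e)''|\d s\leq C
\]
for each of them. Let $g\in C_c^\infty(\Omega)$ and $w=\hat h_L$, where $L\subseteq B^{n+1}$ is a polytope. For small $\varepsilon$, we obtain from \eqref{eq:symm}, \eqref{eq:transfer}, and \eqref{eq:edges} that
\[
\Big|\int f_\varepsilon\d\MA(g,w[n-1];\cdot)\Big|=\Big|\int g\d\MA(f_\varepsilon,w[n-1];\cdot)\Big|\leq\frac Cn\max|g| .
\]
Letting $\varepsilon\to0$ gives the same bound for $f$, and by continuity it holds for all bodies $L\subseteq B^{n+1}$. By Lemma~\ref{le:extend}, every $w\in\fconvf$ agrees on $\Omega$ with a positive multiple of such a function $\hat h_L$. This proves (ii).

\smallskip
(ii)$\Rightarrow$(i). Let $U=u(\Omega)\subset\mathbb S^n$ and define $F\in C(U)$ by $\hat F=f$. By \eqref{eq:transfer},
\[
\int_UF\d S(g,L[n-1],\cdot)=\int_\Omega f\d\MA(\hat g,\hat h_L[n-1];\cdot)
\]
for $g\in C_c^\infty(U)$ and $L\in\K^{n+1}$. Since $\Omega$ is bounded, $\max|\hat g|\leq c(\Omega)\max|g|$. So Proposition~\ref{prop:dc} applies to $F$ in dimension $n+1$, and it yields $M$ such that $\hat h_M+f$ and $\hat h_M-f$ are convex on $\Omega$. Their sum is $\hat h_{2M}$. By Lemma~\ref{le:extend}, the function $\hat h_M+f$ is Lipschitz, and (i) follows.
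\end{proof}

\section{Classification of Valuations of Degree One}
\label{se:class}
We treat bodies and functions together. In this section, $U$ is either $\sn$ or the image $u(\Omega)\subset\sn$ of an open ball $\Omega\subset\R^{n-1}$, and constants $c$ may also depend on $U$. Let $\Val_1(U)$ be the space of continuous, translation invariant valuations $\oZ\colon\Kn\to\R$ of degree one such that $\oZ(K)$ depends only on the restriction of $h_K$ to $U$. We use the norm
\[
\|\oZ\|=\max\{|\oZ(K)|:K\subseteq B^n\},
\]
so that $|\oZ(K)|\leq\|\oZ\|\diam K$. Every such valuation is Minkowski additive; see \cite{mcmullen77} or \cite[Section 6.3]{schneider_cb}. If $A$ is a smooth field with compact support in $U$, then $\oZ_A\in\Val_1(U)$.

We first approximate a valuation by fields that are dominated by a cofactor. The bound does not deteriorate as the approximation improves.

\begin{lemma}
\label{le:approx}
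Let $\oZ\in\Val_1(U)$ with $\|\oZ\|\leq1$, and let $\delta>0$. There exist a smooth field $A$ with compact support in $U$ and $h\in C^\infty(\sn)$ such that
\[
\|\oZ-\oZ_A\|\leq\delta,\qquad 0\leq h\leq c,\qquad Qh>0,\qquad-\cof Qh\leq A\leq\cof Qh .
\]
\end{lemma}
\begin{proof}
The set $\mathcal D=\{\oZ_{G_1}-\oZ_{G_2}:G_1,G_2\in\cG(U)\}$ is convex and symmetric. Let $\Lambda$ be a continuous linear functional on $\Val_1(U)$ with $|\Lambda|\leq1$ on $\mathcal D$. We claim that $\|\Lambda\|\leq c$.

By the Hahn--Banach and Riesz theorems, $\Lambda$ is integration with respect to a signed measure $\mu_+-\mu_-$ on the compact space of bodies in $B^n$. Define $K_\pm\in\Kn$ by $h_{K_\pm}=\int h_K\d\mu_\pm(K)$. Approximating $\mu_\pm$ weakly by finitely supported measures, and using Minkowski linearity and continuity, we get
\[
\Lambda(\operatorname{Y})=\operatorname{Y}(K_+)-\operatorname{Y}(K_-)
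\]
for every $\operatorname{Y}\in\Val_1(U)$. For $f=h_{K_+}-h_{K_-}$ and $G\in\cG(U)$, we thus have $|\int f\,Q^*G|=|\Lambda(\oZ_G)|\leq1$. Lemma~\ref{le:control} gives $M\in\Kn$ with $\diam M\leq c$ and $Q(h_M\pm f)\geq0$ on $U$.

There is $M'\in\Kn$ with $\diam M'\leq c$ and $h_{M'}=h_M+f$ on $U$. If $U=\sn$, this holds because $h_M\pm f$ are support functions with sum $h_{2M}$. Otherwise it follows from Lemma~\ref{le:extend}. The support functions of $K_++M$ and $K_-+M'$ agree on $U$, so $\Lambda(\operatorname{Y})=\operatorname{Y}(M')-\operatorname{Y}(M)$. This proves the claim.

By the bipolar theorem, the closure of $c\mathcal D$ contains the unit ball of $\Val_1(U)$. Hence $\|\oZ-\oZ_A\|\leq\delta$ for some $A=c(G_1-G_2)$ with $G_1,G_2\in\cG(U)$. Apply Lemma~\ref{le:dominate} to $(G_1+G_2)/2$ and multiply the resulting function by $(2c)^{1/r}$.
\end{proof}

Repeated use of Lemmas~\ref{le:approx} and \ref{le:frame} would represent $\oZ$ by an infinite series. To keep the number of terms fixed, we perturb the same $m$ functions at every step.

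\begin{theorem}
\label{thm:local}
There is $N=N(n)$ such that every $\oZ\in\Val_1(U)$ has a representation
\[
\oZ(K)=\sum_{i=1}^N\int f_i\d S(K,L_i[r],\cdot)
\]
with bodies $L_i\subseteq B^n$ and functions $f_i\in C(\sn)$ that vanish outside $U$ and satisfy $|f_i|\leq c\|\oZ\|$.
\end{theorem}
\begin{proof}
We may assume that $\|\oZ\|\leq1$. Let $m$ be as in Lemma~\ref{le:frame}. For a family $f=(f_I)$ of continuous functions and an $m$-tuple $d$ of differences of support functions, put
\[
\Phi(f,d)(K)=\sum_I\int f_I\d S(K,d_I,\cdot).
\]
Let $\theta=2^{-(r+1)}$. Starting from $f^0=0$ and $d^0=0$, we construct $f_I^j\in C_c^\infty(U)$ and $d^j\in C^\infty(\sn)^m$ such that
\begin{equation}
\label{eq:residual}
\operatorname{R}_j=\oZ-\Phi(f^j,d^j)\qquad\text{satisfies}\qquad\|\operatorname{R}_j\|\leq\theta^j .
\end{equation}

Suppose that $f^j$ and $d^j$ are given. By \eqref{eq:ZA}, we have $\operatorname{R}_j\in\Val_1(U)$. Applying Lemma~\ref{le:approx} to $\theta^{-j}\operatorname{R}_j$, we find a smooth field $A_j$ with compact support in $U$ and a smooth function $h_j$ with $0\leq h_j\leq c$ and $Qh_j>0$, such that $\pm A_j\leq\cof Qh_j$ and
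\begin{equation}
\label{eq:first}
\|\operatorname{R}_j-\theta^j\oZ_{A_j}\|\leq\tfrac12\theta^{j+1}.
\end{equation}
For $W=2^{-j}Qh_j$ we have $\pm2^{-jr}A_j\leq\cof W$. We apply Lemma~\ref{le:frame} to $W$, $d^j$, and a number $\delta_j\leq2^{-j}$ that will be chosen below. This gives $e^j\in C^\infty(\sn)^m$ and $g^j_I\in C_c^\infty(U)$ with $|g_I^j|\leq c$ and
\[
2^{-jr}A_j=\sum_Ig_I^j\Cof\big(Q(d^j+e^j)_I\big).
\]
Set
\[
d^{j+1}=d^j+e^j,\qquad f^{j+1}=f^j+(n-1)2^{-j}g^j .
\]
By \eqref{eq:ZA}, we have $\Phi(f^{j+1},d^{j+1})=\Phi(f^j,d^{j+1})+\theta^j\oZ_{A_j}$, and therefore
\begin{equation}
\label{eq:split}
\operatorname{R}_{j+1}=\big(\operatorname{R}_j-\theta^j\oZ_{A_j}\big)+\big(\Phi(f^j,d^j)-\Phi(f^j,d^j+e^j)\big).
\end{equation}
Now
\[
e_i^j=(2^{-j}h_j+e_i^j)-2^{-j}h_j
\]
is a difference of two support functions by Lemma~\ref{le:frame}(a), and the first of them lies within $\delta_j$ of the second. The functions $f^j$, $d^j$, and $h_j$ were fixed before $\delta_j$. The integral of a fixed continuous function with respect to a mixed area measure is uniformly continuous on bounded sets of bodies. Hence the second bracket in \eqref{eq:split} has norm at most $\frac12\theta^{j+1}$ if $\delta_j$ is small enough. Together with \eqref{eq:first}, this proves \eqref{eq:residual} for $j+1$.

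The functions $f_I^j$ converge uniformly to continuous functions $f_I$ that vanish outside $U$ and satisfy $|f_I|\leq c$. The series
\[
h_{M_0}=\sum_{j\geq0}2^{-j}h_j,\qquad h_{M_i}=\sum_{j\geq0}\big(2^{-j}h_j+e_i^j\big),\quad i=1,\ldots,m,
\]
are uniformly convergent series of support functions, and they define bodies $M_0,\ldots,M_m\subseteq cB^n$. Each $d_i^j$ is the difference of the corresponding partial sums. Put $d_i=h_{M_i}-h_{M_0}$. By weak continuity, $\Phi(f^j,d^j)(K)\to\Phi(f,d)(K)$ for every $K$, so $\oZ=\Phi(f,d)$ by \eqref{eq:residual}. Finally, \eqref{eq:polar} gives the required form with $N=(4m)^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bodies}]
Each map $K\mapsto\int f\d S(K,L[n-2],\cdot)$ is continuous, translation invariant, and Minkowski linear. It is a valuation, since $(K\cup K')+(K\cap K')=K+K'$ whenever $K\cup K'$ is convex. The converse is the case $U=\sn$ of Theorem~\ref{thm:local}.
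\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functions}]
Each map $v\mapsto\int\zeta\d\MA(v,w[n-1];\cdot)$ is continuous, additive, and homogeneous of degree one, and it vanishes on affine functions. It is a valuation, since the maximum and the minimum of two functions add up to their sum.

Conversely, let $\oZ$ have the stated properties. By Knoerr's theorem that such valuations have compact support \cite[Theorem 2 and Section 6]{knoerr_support}, there is an open ball $\Omega\subset\Rn$ such that $\oZ(v)$ depends only on $v|_\Omega$. Hence the valuation $K\mapsto\oZ(\hat h_K)$ on $\K^{n+1}$ belongs to $\Val_1(u(\Omega))$. Theorem~\ref{thm:local} in dimension $n+1$ and \eqref{eq:transfer} give
\[
\oZ(v)=\sum_{i=1}^N\int_{\Rn}\hat f_i\d\MA(v,\hat h_{L_i}[n-1];\cdot)
\]
for all $v=\hat h_K$, where the continuous functions $\hat f_i$ vanish outside $\Omega$. Both sides depend only on $v|_\Omega$. By Lemma~\ref{le:extend}, the identity holds for every $v\in\fconvf$.
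\end{proof}

\section{Classification in Low Dimensions}
\label{se:low}
\begin{proof}[Proof of Corollaries~\ref{cor:three} and \ref{cor:plane}]
All terms in the two formulas are valuations with the stated properties. Conversely, a continuous, translation invariant valuation on $\K^3$ is a sum of parts of degrees $0,1,2,3$. The first part is constant, and the others are described by Theorem~\ref{thm:bodies}, Theorem~\ref{thm:mcmullen}, and Hadwiger's characterization of volume. A continuous, dually epi-translation invariant valuation on $\fconvt$ is a sum of parts of degrees $0,1,2$ by \cite[Theorem 4]{clm_hom}. The first is constant, the second is described by Theorem~\ref{thm:functions}, and the third by \cite[Theorem 5]{clm_hom}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vector}]
By \cite[Theorem 1.4]{mm_klain}, the operator $\om_\zeta$ is a continuous, vertically translation invariant valuation, and
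\begin{equation}
\label{eq:cov}
\om_\zeta(v+\langle y,\cdot\rangle)=\om_\zeta(v)+y\int\zeta\d\MA(v;\cdot).
\end{equation}
The map $t\mapsto\om_\zeta(v+tw)$ is a polynomial of degree at most $3$ on $[0,\infty)$. This is clear for smooth $v$ and $w$, and it follows by continuity in general. Thus $\om_\zeta(v,w)$ is a fixed linear combination of the values $\om_\zeta(v+tw)$ for $t=0,1,2,3$. In particular, it is a continuous, vertically translation invariant valuation in $v$. Replacing $v$ by $v+tw$ in \eqref{eq:cov} and differentiating gives
\[
\om_\zeta(v+\langle y,\cdot\rangle,w)=\om_\zeta(v,w)+y\int\zeta\d\MA(v,w;\cdot).
\]
Moreover, $\os(v)=-\int v\nabla\eta\d x$ is continuous and additive, vanishes on constants, and satisfies $\os(v+\langle y,\cdot\rangle)=\os(v)+y$. Hence every map of the stated form has the required properties.

Conversely, let $\oz$ have these properties. The associated map $\oz^0$ is a continuous, dually epi-translation invariant valuation, by the dual form of \cite[Lemma 3.2]{mm_klain}. Write it as in Corollary~\ref{cor:plane}, with data $c_0$, $\zeta_i$, and $w_i$. By the identities above,
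\[
v\mapsto\oz(v)-c_0\os(v)-\sum_{i=1}^N\om_{\zeta_i}(v,w_i)-\om_{\zeta_0}(v)
\]
is a continuous, dually epi-translation invariant valuation. Applying Corollary~\ref{cor:plane} to its two coordinates completes the proof.
\end{proof}

\end{document}
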